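\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\newtheorem*{note}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{On the fixed point sets of connected compact\\ Lie groups acting on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
We determine the fixed point sets of smooth actions of an arbitrary nonabelian connected compact Lie group on standard spheres. They are exactly the closed stably parallelizable manifolds whose components all have the same dimension.

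Bibliography: 22 titles.

\smallskip
\textbf{Keywords:} compact Lie group, fixed point set, action on a sphere.
\end{quote}

\section{Introduction}

Throughout, manifolds, maps and actions are smooth and subgroups are closed. Representations are real, orthogonal and finite-dimensional unless stated otherwise. Actions need not be effective. Let $G$ be a compact Lie group.

\begin{df} A closed manifold, possibly with components of different dimensions, is \emph{$G$-realizable} if it is diffeomorphic to the fixed point set of an action of $G$ on some standard sphere $S^n$.
\end{df}

\begin{df} A closed $G$-manifold $Q$ is \emph{framed} if it is equipped with an isomorphism of $G$-vector bundles $TQ\oplus(Q\times W_1)\cong Q\times W_2$, where $W_1$ and $W_2$ are representations of $G$.
\end{df}

Describing the $G$-realizable manifolds is a classical problem on transformation groups; see \cite{Bre} and the survey \cite{P02}. The question whether a single point can occur goes back to Montgomery and Samelson \cite{MS}.

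Most known results concern finite groups. Stein \cite{St} gave the first action with one fixed point, and Laitinen and Morimoto \cite{LM} found all finite groups that have such an action. Morimoto and Pawa\l owski \cite{MP} and Morimoto \cite{Mor} described the realizable manifolds for finite perfect groups and some other classes of finite groups.

Now let $G$ be connected. If $G$ is a torus, Smith theory allows only homology spheres. For nonabelian $G$, Oliver \cite{Oli} constructed actions on disks without fixed points, and Pawa\l owski \cite{P89} realized stably parallelizable manifolds as fixed point sets on disks. Restricting such actions to the boundary gives fixed point sets on spheres, but only ones that bound. Beyond this, the closest result known to us is Petrie's theorem \cite{Pet} that $\mathrm{SO}(3)$ and $\mathrm{SU}(2)$ act on homotopy spheres with one fixed point.

We solve the problem for all nonabelian connected groups. The next two theorems are proved in \S\,\ref{proofs}.

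\begin{theorem}\label{nec} If a connected compact Lie group acts on a homotopy sphere, then the fixed point set is stably parallelizable and its components all have the same dimension.
\end{theorem}

\begin{theorem}\label{suf} Let $G$ be a nonabelian connected compact Lie group. Every closed stably parallelizable manifold whose components all have the same dimension is $G$-realizable.
\end{theorem}

\begin{cor} For a nonabelian connected compact Lie group $G$, a closed manifold is $G$-realizable if and only if it is stably parallelizable and its components all have the same dimension.
\end{cor}

Thus the answer does not depend on $G$, and framed bordism imposes no restriction. For instance, every exotic sphere is $G$-realizable, whether or not it bounds a parallelizable manifold.

\begin{note} The actions that we construct factor through a simple quotient of $G$ with trivial centre. We give no estimate for the dimension of the sphere.
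\end{note}

The earlier constructions on spheres use equivariant surgery. That method needs a gap hypothesis: roughly, for isotropy groups $L\subsetneq K$, the fixed point set of $K$ must have at most half the dimension of that of $L$. We use such an inequality for only one subgroup $L$ at a time, and in this form it can always be arranged (\S\,\ref{reps}). This suffices to make certain families of diffeomorphisms equivariant near all nonfree orbits (\S\,\ref{fam}). Ordinary surgery then takes care of the free orbits. Our use of proper normalizers is related to their role in \cite{LM}.

\section{Notation and auxiliary facts}

We write $\g$ for the Lie algebra of $G$ and $G_y$ for the isotropy group of a point $y$. The unit disk and sphere of a representation $U$ are $D(U)$ and $S(U)$. We call $U$ \emph{reduced} if $U^G=0$. The slice theorem, equivariant embeddings in representations, invariant collars and tubular neighbourhoods, and Smith theory \cite{Bre} are used freely. Corners are rounded without comment.

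\emph{From here to the end of \S\,\ref{fam}, the group $G$ is connected, nonabelian and simple, with trivial centre.} Hence $N_G(H)\ne G$ for every subgroup $H\ne1,G$.

A conjugation invariant set $\mathcal F$ of subgroups is called separating if, whenever $H\lhd K$ and $K/H$ is solvable, it contains both or neither of $H$ and $K$. We need the following theorem of Oliver \cite{Oli} (see also \cite[\S\,5.11]{tD}). \emph{If $\mathcal F$ is nonempty, separating and closed in the space of subgroups, then $G$ acts on a disk so that the fixed point set of $H$ is a disk for $H\in\mathcal F$ and is empty otherwise.} The set of proper subgroups satisfies these conditions, because $G$ has no nontrivial solvable quotient and a semisimple group is not a limit of proper subgroups.

\begin{lemma}\label{X} There are a reduced representation $V_0$ and a compact invariant submanifold $X\subset V_0\sm0$ of codimension $0$ such that $X^H$ is contractible for every $H\ne G$.
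\end{lemma}

\begin{proof} Embed Oliver's disk for the set of proper subgroups in $W\oplus\R^j$, with $W$ reduced, and let $(w,t)$ be the components of the embedding. There are no fixed points, so $w$ never vanishes. Therefore $(w,w\otimes t)$ is an embedding in the reduced representation $V_0=W\oplus(W\otimes\R^j)$. Let $X$ be a small normal disk bundle of the image.
\end{proof}

Fix $X$ and $V_0$. A $G$-manifold is a $G$-CW complex \cite{Ill}, so obstruction theory and smooth approximation give the following.

\begin{cor}\label{univ} Let $A$ be a $G$-manifold without fixed points. There is a $G$-map $A\to X$, and any two such maps are $G$-homotopic. A $G$-map to $X$ defined near a closed invariant subset of $A$ agrees near this subset with a $G$-map defined on all of $A$.
\end{cor}

\begin{df} Let $A$ and $B$ be $G$-manifolds. A \emph{family} of maps $A\to B$ is a $G$-map $\gamma\colon X\times A\to B$. We write $\gamma_\xi(a)=\gamma(\xi,a)$, so that $\gamma_{g\xi}(ga)=g\gamma_\xi(a)$.
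\end{df}

Each map $\gamma_\xi$ is $G_\xi$-equivariant. On an invariant subset where it is independent of $\xi$, it is $G$-equivariant.

\begin{lemma}\label{ext} Let $B$ be a $G$-manifold without boundary and let $e_t$, $0\le t\le1$, be a path of families of embeddings $C\to B$. Suppose that $C$ is compact, or that the embeddings are proper and independent of $t$ outside a compact subset of $C$. Then $e_{t,\xi}=\theta_{t,\xi}\circ e_{0,\xi}$ for a path $\theta_t$ of families of diffeomorphisms of $B$ that starts at the identity and is the identity outside a compact set.
\end{lemma}

\begin{proof} Extend the velocity field to a compactly supported vector field on $[0,1]\times X\times B$ tangent to $B$. Average it over $G$ and integrate.
\end{proof}

\section{Representations}\label{reps}

\begin{lemma}\label{gap} Let $L\ne G$ be a subgroup.
\begin{enumerate}
\item[\rm1)] There is a reduced representation $U$ of $G$ such that $\dim U^L>2\dim U^K$ for all subgroups $K\supsetneq L$.
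\item[\rm2)] For every nontrivial irreducible representation $\rho$ of $L$ there is a reduced representation $U$ of $G$ such that $\dim\Hom_L(\rho,U)>\dim U^L$.
\end{enumerate}
\end{lemma}

\begin{proof} Give $G$ a bi-invariant metric; all Haar measures will have total mass $1$. For $\delta>0$ choose a nonzero smooth central function $\psi\ge0$ supported within $\delta/2$ of the identity, with $\psi(g^{-1})=\psi(g)$. Then $\varphi=\psi*\psi$ is nonnegative and is supported within $\delta$ of the identity. Expand it in the characters of the complex irreducible representations $E_\lambda$:
\[
\varphi=\sum_\lambda c_\lambda\chi_\lambda,\qquad c_\lambda\ge0,\qquad \sum_\lambda c_\lambda\dim E_\lambda<\infty .
\]
The coefficient $c_1$ of the trivial character is positive.

1) A subgroup lying in a sufficiently small neighbourhood of $L$ is conjugate to a subgroup of $L$ \cite{MZ}, so it cannot contain $L$ properly. We may therefore choose $\delta$ so that every $K\supsetneq L$ has an element at distance more than $2\delta$ from $L$. Let $\Omega\subset K/L$ be the set of cosets within distance $\delta$ of $L$. Some translate of $\Omega$ is disjoint from $\Omega$, so $\Omega$ has measure at most $1/2$.

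The function $xL\mapsto\int_L\varphi(xl)\,dl$ on $K/L$ vanishes outside $\Omega$. It equals $\sum c_\lambda\tr(x\Pi_\lambda)$, where $\Pi_\lambda$ is the orthogonal projection onto $E_\lambda^L$. Hence it is bounded by $\sum c_\lambda\tr\Pi_\lambda=\int_L\varphi$. It follows that $2\int_K\varphi\le\int_L\varphi$, that is,
\[
\sum_{\lambda\ne1}c_\lambda\bigl(\dim E_\lambda^L-2\dim E_\lambda^K\bigr)\ge c_1>0 .
\]
Each bracket is at most $\dim E_\lambda$ in absolute value. So we can truncate the sum and replace the $c_\lambda$ by nearby nonnegative rationals, keeping it positive for all $K$ at once. Clearing denominators gives integers $n_\lambda\ge0$. Let $U$ be the real representation underlying $\bigoplus_{\lambda\ne1} n_\lambda E_\lambda$.

2) For small $\delta$ we have $\chi_\rho\ge1$ on the part of $L$ within $\delta$ of the identity. If $\dim\rho\ge2$ this follows by continuity, and if $\dim\rho=1$ the kernel of $\rho$ is open in $L$. Thus $\int_L\varphi\cdot(\chi_\rho-1)\ge0$. The trivial character contributes $-c_1$ to this integral, so $\int_L\chi_\lambda\cdot(\chi_\rho-1)>0$ for some $\lambda\ne1$. Take the real representation underlying $E_\lambda$.
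\end{proof}

\begin{lemma}\label{sep} For every representation $W$ there are a reduced representation $U$ and a $G$-map $p\colon W\to U$ such that the following hold for all $y\in W$ and all subgroups $H$ with $G_y\subset H\ne G$.
\begin{enumerate}
\item[\rm(a)] If $G_y\ne H$ and $u\in U^H$, then the isotropy group of $u+p(y)$ is $G_y$.
\item[\rm(b)] If $G_y\ne H$, the subgroup $H'$ is conjugate to $H$, and $p(y)-p(y')\in U^H+U^{H'}$, then $y'\in Gy$.
\item[\rm(c)] Suppose that $dp_y(v)\in U^H+\zeta U^H$ for some $\zeta\in\g$. Then $v\in\g y$ if $G_y\ne H$, and $v\in\g y+W^H$ if $G_y=H$.
\end{enumerate}
The same is then true for $\ep p$, for every $\ep>0$.
\end{lemma}

\begin{proof} Up to conjugacy there are finitely many isotropy groups $L\ne G$ in $W$, and for each of them finitely many nontrivial irreducible summands $\rho$ of $W|_L$. Let $U_1,\dots,U_r$ be the representations given by Lemma~\ref{gap} for these $L$ and $\rho$.

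Let $f_k$ be finitely many generators of the algebra $\R[W]^G$. For each $i$, let $F_{ij}$ be finitely many generators of the $\R[W]^G$-module of polynomial $G$-maps $W\to U_i$. The components of $p$ are all the maps $F_{ij}$ and $f_kF_{ij}$, each taking values in its own copy of $U_i$. The representation $U$ is the sum of these copies.

Put $L=G_y$. By the slice theorem, smooth $G$-maps $W\to U_i$ take every value in $U_i^L$ at $y$. Moreover, every linear $L$-map $W\to U_i$ vanishing on $\g y$ is the differential at $y$ of a smooth $G$-map. Polynomial $G$-maps are $C^1$-dense in the smooth ones on compact sets. In particular, the vectors $F_{ij}(y)$ span $U_i^L$.

(a) The isotropy group $K$ of $u+p(y)$ contains $L$. Since $p(y)\in U^H+U^K$, we get $U_i^L\subset U_i^H+U_i^K$ for all $i$. If $K\ne L$, this contradicts part 1) of Lemma~\ref{gap}.

(b) If $y'\notin Gy$, then $f_k(y)\ne f_k(y')$ for some $k$. The vector $(f_k(y)-f_k(y'))F_{ij}(y)$ is a linear combination of
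\[
F_{ij}(y)-F_{ij}(y')\quad\text{and}\quad(f_kF_{ij})(y)-(f_kF_{ij})(y').
\]
Hence $U_i^L\subset U_i^H+U_i^{H'}$ for all $i$, which gives the same contradiction.

(c) The subspace $J_i=U_i^H+\zeta U_i^H$ has dimension at most $2\dim U_i^H$. It contains all the vectors $dF_{ij}(v)$ and $df_k(v)F_{ij}(y)$. By the Leibniz rule it contains $dF_y(v)$ for every polynomial $G$-map $F\colon W\to U_i$, and so for every smooth one. Let $s$ be the component of $v$ orthogonal to $\g y$. Then $\ell(s)\in J_i$ for every linear $L$-map $\ell\colon(\g y)^\perp\to U_i$.

Suppose that $s$ has a nonzero projection $s_\rho$ to a nontrivial irreducible summand $\rho$ of $(\g y)^\perp$. The vectors $\ell(s_\rho)$, $\ell\in\Hom_L(\rho,U_i)$, form a subspace of $J_i$ of dimension $\dim\Hom_L(\rho,U_i)$, orthogonal to $U_i^H$. Thus
\[
\dim\Hom_L(\rho,U_i)\le\dim U_i^H\le\dim U_i^L
\]
for all $i$, contrary to part 2) of Lemma~\ref{gap}. Therefore $s\in W^L$. If $s\ne0$, then $U_i^L\subset J_i$ for all $i$, and part 1) forces $L=H$.
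\end{proof}

\section{Families of diffeomorphisms}\label{fam}

In this section $A$ and $B$ are $G$-manifolds with no boundary, no fixed points and finitely many orbit types.

\begin{df} The \emph{support} of a family of diffeomorphisms $\gamma_\xi\colon A\to B$ is the complement of the largest open subset of $A$ on which $\gamma_\xi$ is independent of $\xi$. A \emph{system} is a family of diffeomorphisms with compact support. Two systems are \emph{isotopic} if they are joined by a path of systems that is stationary outside a compact subset of $A$.
\end{df}

Let $U$ be a reduced representation. By Corollary~\ref{univ} there is a $G$-map $h\colon X\times U\to X$ such that $h(\xi,u)$ is independent of $\xi$ for large $|u|$. If $\gamma$ is a system with support $Z$, then
\[
\gamma^U_\xi(a,u)=\bigl(\gamma_{h(\xi,u)}(a),u\bigr)
\]
is a system of diffeomorphisms $A\times U\to B\times U$ with support in $Z\times U$. We call it a \emph{stabilization} of $\gamma$. A stabilization of a stabilization of $\gamma$ is again a stabilization of $\gamma$.

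\begin{lemma}\label{germ} Let $\gamma$ be a system and $\Sigma\subset A$ an invariant submanifold, closed as a subset. If $\gamma_\xi|_\Sigma$ is independent of $\xi$, then $\gamma$ is isotopic to a system whose support misses $\Sigma$.
\end{lemma}

\begin{proof} Let $Z$ be the support. Choose a $G$-map $s\colon A\to X$ and a $G$-homotopy $l_t\colon X\times A\to X$ with $l_0(\xi,a)=\xi$ and $l_1(\xi,a)=s(a)$. Put $\Phi_{t,\xi}(a)=\gamma_{l_t(\xi,a)}(a)$. This map agrees with $\gamma_\xi$ on $\Sigma$ and outside $Z$. Also $\Phi_{0,\xi}=\gamma_\xi$, and $\Phi_{1,\xi}$ is independent of $\xi$.

For $a\in\Sigma$ the derivative of $\gamma_\eta(a)$ with respect to $\eta$ vanishes, so $d\Phi_{t,\xi}$ is invertible at $a$. Hence all the maps $\Phi_{t,\xi}$ embed one fixed neighbourhood of the compact set $\Sigma\cap Z$. Their velocity field vanishes on $\gamma_\xi(\Sigma)$ and near $\gamma_\xi(\Sigma\sm Z)$. Multiply it by an invariant function that has small compact support and equals $1$ near $\gamma_\xi(\Sigma\cap Z)$, and integrate. The resulting isotopy carries $\gamma_\xi$ to a diffeomorphism equal to $\Phi_{1,\xi}$ near $\Sigma$.
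\end{proof}

\begin{lemma}\label{step} Let $\gamma$ be a system with support $Z$, and let $H\ne1$ be maximal among the isotropy groups of points of $Z$. Then some stabilization of $\gamma$ is isotopic to a system with the following property: every isotropy group in its support is contained in an isotropy group of a point of $Z$, and none is conjugate to $H$.
\end{lemma}

\begin{proof} Replace $A$ by an invariant neighbourhood of $Z$ in which each isotropy group is contained in an isotropy group of a point of $Z$. Replace $B$ by the image of this neighbourhood, which does not depend on $\xi$. An isotopy constructed for the new manifolds extends to the old ones, since it is stationary outside a compact set.

Every point of $A^H$ now has isotropy group $H$. The same holds for $b\in B^H$: if $\xi\in X^{G_b}$, then $G_b$ fixes $\gamma_\xi^{-1}(b)$, so $G_b=H$.

Embed $X\times A$ in a representation $W$ by a product of equivariant embeddings. Lemma~\ref{sep} gives $G$-maps $p_1\colon W\to U_1$ and $p_2\colon W\oplus U_1\to U_2$. Put $U=U_1\oplus U_2$, choose a stabilization $\gamma^U$, and let $Z'$ be its support. The points of $A\times U$ whose isotropy group is conjugate to $H$ form a submanifold
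\[
\Sigma=G\times_{N_G(H)}(A^H\times U^H),
\]
closed as a subset. It is a bundle over $P=G/N_G(H)$. For $z=(a,u_1,u_2)\in\Sigma$ we write $q\in P$ for its projection and $H_q$ for its isotropy group. By Lemmas~\ref{ext} and~\ref{germ}, it suffices to deform the family of embeddings $\gamma^U_\xi|_\Sigma$, within a compact subset of $\Sigma$, to an embedding independent of $\xi$.

Since $N_G(H)\ne G$, Corollary~\ref{univ} gives a $G$-map $P\to X$, $q\mapsto\xi_q$, and a $G$-homotopy $k_t\colon X\times P\to X$ with $k_0(\xi,q)=\xi$ and $k_1(\xi,q)=\xi_q$. Let $\mu$ be an invariant compactly supported function on $\Sigma$ that equals $1$ near $\Sigma\cap Z'$. Define $\Psi^\ep_{t,\xi}\colon\Sigma\to B\times U$ by
\[
\Psi^\ep_{t,\xi}(z)=\gamma^U_{k_t(\xi,q)}(z)+\ep\mu(z)\bigl(p_1(\xi,a),\,p_2(\xi,a,u_1)\bigr),
\]
where the last term is added to the $U$-coordinate. For fixed $t$ and $\ep$ this is a family of proper maps, equal to $\gamma^U$ outside the support of $\mu$.

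The map $\Psi^0_{0,\xi}$ is $\gamma^U_\xi|_\Sigma$. The map $\Psi^0_{1,\xi}$ is independent of $\xi$ and sends each fibre $(A\times U)^{H_q}$ diffeomorphically onto $(B\times U)^{H_q}$, so it is an embedding too. Hence $\Psi^\ep_{0,\xi}$ and $\Psi^\ep_{1,\xi}$ are embeddings for all small $\ep\ge0$. It remains to prove that for small $\ep>0$ all the maps $\Psi^\ep_{t,\xi}$ are injective immersions.

The map $\Psi^0_{t,\xi}$ embeds each fibre of $\Sigma\to P$. If $z\notin Z'$, then $\Psi^0_{t,\xi}(z)=\gamma^U_\eta(z)$ for every $\eta\in X$. Consequently two distinct points $z,z'$ with the same image under $\Psi^0_{t,\xi}$ lie in $Z'$ and have $q\ne q'$. Likewise a nonzero vector $\dot z$ in the kernel of its differential is based in $Z'$ and has projection $\dot q\ne0$.

Consider a sequence of double points of the maps $\Psi^\ep_{t,\xi}$ with $\ep\to0$. By properness it stays in a compact set. A subsequence converges either to a double point of some $\Psi^0_{t,\xi}$ or, after normalizing the differences in a chart, to a unit kernel vector. A sequence of unit kernel vectors also subconverges to one. So it is enough to exclude the following two cases for every $\ep>0$, at points near which $\mu=1$.

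\smallskip
\textbf{Case 1.} $\Psi^\ep_{t,\xi}(z)=\Psi^\ep_{t,\xi}(z')$ and $q\ne q'$.

Put $y=(\xi,a,u_1)$ and $y'=(\xi,a',u_1')$. Then $G_y=G_{(\xi,a)}=G_\xi\cap H_q$, and similarly for $y'$. If $G_y=H_q$ and $G_{y'}=H_{q'}$, the common image is fixed by both $H_q$ and $H_{q'}$. This forces $H_q=H_{q'}$, that is, $q=q'$.

We may therefore assume that $G_y\ne H_q$. Comparing $U_2$-coordinates gives
\[
p_2(y)-p_2(y')\in U_2^{H_q}+U_2^{H_{q'}}.
\]
By Lemma~\ref{sep}(b), $y'=gy$ for some $g\in G$. Comparing $U_1$-coordinates now shows that $g$ fixes $u_1+\ep p_1(\xi,a)$. By Lemma~\ref{sep}(a), $g$ fixes $(\xi,a)$. Hence $a'=a$ and $q'=q$, a contradiction.

\smallskip
\textbf{Case 2.} $d\Psi^\ep_{t,\xi}(\dot z)=0$, where $\dot z=(\dot a,\dot u_1,\dot u_2)\in T_z\Sigma$ and $\dot q\ne0$.

Choose $\zeta\in\g$ with $\dot q=\zeta q$. Then $\dot z-\zeta z$ is tangent to the fibre, so $\dot u_2\in U_2^{H_q}+\zeta U_2^{H_q}$. Put $y=(\xi,a,u_1)$ and $v=(0,\dot a,\dot u_1)$. We have $\dot u_2+\ep\,dp_2(v)=0$, so Lemma~\ref{sep}(c) applies.

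If $G_y\ne H_q$, then $v=\zeta'y$ for some $\zeta'\in\g$. The $U_1$-coordinate gives $\zeta'(u_1+\ep p_1(\xi,a))=0$. By Lemma~\ref{sep}(a) we get $\dot a=\zeta'a=0$, contrary to $\dot q\ne0$.

If $G_y=H_q$, then $v-\zeta'y$ is $H_q$-fixed for some $\zeta'\in\g$. In particular $\dot q=\zeta'q$. Hence the tangent vector $(0,\dot z)-\zeta'(\xi,z)$ of $X\times\Sigma$ at the $H_q$-fixed point $(\xi,z)$ is $H_q$-fixed. Apply the differential of the $G$-map $\Psi^\ep_t\colon X\times\Sigma\to B\times U$. We find that $\zeta'w$ is $H_q$-fixed, where $w=\Psi^\ep_{t,\xi}(z)$. The isotropy group of $w$ is exactly $H_q$, so $\zeta'$ lies in the Lie algebra of $N_G(H_q)$. Again $\dot q=0$, a contradiction.
\end{proof}

\begin{prop}\label{free} Every system $\gamma$ has a stabilization $\gamma^U$ isotopic to a system whose support consists of free orbits. Here $U$ may be replaced by its sum with any reduced representation.
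\end{prop}

\begin{proof} We first show how two steps are combined. Suppose that $\gamma^t$ is an isotopy from $\gamma^{U_1}$ to $\gamma'$, and that $(\gamma')^{U_2}$, formed with a map $h$, is isotopic to $\gamma''$. Choose $R$ such that, for $|u|\ge R$, the map $h(\xi,u)$ is independent of $\xi$ and the second isotopy is stationary. Let $\lambda\colon[0,\infty)\to[0,1]$ equal $1$ on $[0,R+1]$ and $0$ on $[R+2,\infty)$. The system
\[
(z,u)\mapsto\bigl(\gamma^{\lambda(|u|)}_{h(\xi,u)}(z),u\bigr),\qquad z\in A\times U_1,\ u\in U_2,
\]
is isotopic to $(\gamma^{U_1})^{U_2}$, by shrinking $\lambda$ to zero. It equals $(\gamma')^{U_2}$ for $|u|\le R+1$, so the second isotopy can be performed on it. The result has the same support as $\gamma''$. Taking $\gamma''=(\gamma')^{U_2}$ shows that $U$ may be enlarged as stated.

To a system with nonempty support assign a triple $(d,c,n)$. Here $(d,c)$ is the lexicographically largest value of $(\dim H,|\pi_0H|)$ over the isotropy groups $H$ in the support, and $n$ is the number of conjugacy classes attaining it. If $(d,c)\ne(0,1)$, Lemma~\ref{step} lowers the triple lexicographically or empties the support. Induction on the triple finishes the proof.
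\end{proof}

We now construct the system to which this will be applied. The argument is a parametrized form of Mazur's stable equivalence argument \cite{Maz}.

Let $X'\subset V_0\sm0$ be the open set obtained by adding a small open collar to $X$. Put
\[
V=V_0\oplus V_0,\qquad N=X'\times V_0\subset V.
\]
The manifold $N$ is contractible and has no fixed points. It is the interior of a compact $G$-manifold, so $N=N_0\cup(\partial N_0\times[0,\infty))$ with $N_0$ compact.

\begin{lemma}\label{Gamma} There are a $G$-diffeomorphism $\tau$ of $N$, equal to a positive translation on $\partial N_0\times[0,\infty)$, and a family of diffeomorphisms $\Gamma_\xi\colon V\to N$ such that
\[
\Gamma_\xi(x)\notin N_0,\qquad\Gamma_\xi(2x)=\tau\Gamma_\xi(x)\qquad(|x|\ge1).
\]
\end{lemma}

\begin{proof} Put $D=D(V)$. For small $\delta$ the maps $x\mapsto(\xi,0)+\delta x$ form a family of embeddings $D\to N$. Choose a compact invariant submanifold $K\subset X'$ of codimension $0$ with $N_0\subset K\times V_0$. Choose also a $G$-homotopy $f_t\colon X\times X'\to X'$ with $f_0(\xi,x)=x$ and $f_1(\xi,x)=\xi$. Consider, one after another, the following paths of families of embeddings $K\to N$:
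\[
x\mapsto(x,t(x-\xi)),\qquad x\mapsto(f_t(\xi,x),x-\xi),\qquad x\mapsto(\xi,c(x-\xi)).
\]
Here $t$ runs from $0$ to $1$, and $c$ decreases from $1$ to a small positive number. Together they move $K\times0$ into the interior of the small disk about $(\xi,0)$.

Extend this isotopy by Lemma~\ref{ext} and apply its inverse to the small disks. The new disks contain $K\times0$ in their interiors. After a dilation of the second factor of $N$ they contain $N_0$. We obtain a family of embeddings $e_\xi\colon D\to N$, isotopic to the initial one, with $N_0\subset\Int e_\xi(D)$.

Let $\tau$ be a map of the flow of an invariant vector field that equals $\partial/\partial t$ on the collar. Take the time so large that $e_\xi(D)\subset\Int\tau(N_0)$ for all $\xi$. Then $j_\xi=(\tau e_\xi)^{-1}e_\xi$ is a family of embeddings $D\to\Int D$.

As $N$ is open in $V$, all the differentials involved take values in $\GL(V)$. Those of $e$ and $\tau$ are $G$-homotopic to the constant map $\id_V$. Hence so is $\xi\mapsto(dj_\xi)_0$. By shrinking, translating and linearizing, we see that the family $j$ is isotopic in $\Int D$ to $x\mapsto x/2$. Lemma~\ref{ext} gives a family of diffeomorphisms $\theta_\xi$ of $D$, equal to the identity near $\partial D$, with $\theta_\xi(x/2)=j_\xi(x)$.

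Put $\Gamma_\xi(x)=\tau e_\xi\theta_\xi(x/2)$ for $|x|\le2$. Then $\Gamma_\xi=e_\xi$ on $D$, and $\Gamma_\xi(x)=\tau\Gamma_\xi(x/2)$ for $|x|$ close to $2$. Extend $\Gamma_\xi$ to $V$ by the latter formula. The disks $\tau^ie_\xi(D)$ increase and exhaust $N$, so $\Gamma_\xi$ is a diffeomorphism.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem~\ref{nec}}

Let a connected compact Lie group $G$ act on a homotopy sphere $M$, and put $F=M^G$. For a subgroup $K$ and a compact $G$-manifold $Y$, the composite
\[
KO_G(Y)\to KO_K(Y)\to KO_G(Y)
\]
of restriction and transfer is multiplication by $\sum(-1)^iH^i(G/K;\R)\in RO(G)$; see \cite{LMS,tD}. As $G$ is connected, this element is the integer $\chi(G/K)$. Thus
\begin{equation}\label{tr}
\chi(G/K)\ \text{annihilates the kernel of}\ KO_G(Y)\to KO_K(Y).
\end{equation}

We may assume that $F$ has a component $F_0$ of positive dimension. Remove from $M$ a small open invariant disk centred at a point of $F_0$. The remainder $M_0$ is compact and acyclic, and $F'=F\cap M_0$ meets every component of $F$. Fix $y\in F'$ and put
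\[
\alpha=[TM|_F]-[F\times T_yM]\in KO_G(F).
\]

Let $T$ be a maximal torus. For a prime $p$, let $K\subset N_G(T)$ be the preimage of a Sylow $p$-subgroup of the Weyl group. Then $\chi(G/K)$ is prime to $p$. By Smith theory $M_0^K$ is $\Z/p$-acyclic, so its reduced real, complex and quaternionic $K$-groups are finite of order prime to $p$. Decompose $TM|_{M_0^K}$ into $K$-isotypic parts. It follows that the image of $\alpha$ in $KO_K(F')$ has finite order prime to $p$. By \eqref{tr}, the same holds for $\alpha|_{F'}\in KO_G(F')$.

This is true for all $p$, so $\alpha|_{F'}=0$. Taking $G$-fixed subbundles, we conclude that $TF|_{F'}$ has constant rank and is stably trivial.

It remains to treat $F_0$, whose tangent bundle is now known to be stably trivial outside a disk. Such a manifold is stably parallelizable if its signature is zero \cite[proof of Theorem~3.1]{KM}. The manifold $M^T$ is an integral homology sphere. If $F=M^T$, the signature is zero. Otherwise $F$ lies in the complement of an open disk in $M^T$, which is acyclic. Then $\alpha$ vanishes in $KO_T(F)$ and is a torsion element by \eqref{tr}. The rational Pontryagin classes of $F_0$ vanish, and so does its signature.

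This proves Theorem~\ref{nec}.

\subsection{Proof of Theorem~\ref{suf}}

A nonabelian connected compact Lie group has a nonabelian simple quotient with trivial centre. We replace $G$ by this quotient and return to the notation of \S\,\ref{fam}.

\begin{prop}\label{one} For every reduced representation $U_0$ there is a framed $G$-manifold $M$ which is a homotopy sphere, has exactly one fixed point, and has tangent representation containing $U_0$ at that point.
\end{prop}

\begin{proof} Lemma~\ref{Gamma} gives a system $\gamma$ of diffeomorphisms between the closed manifolds
\[
A=(V\sm0)/(x\sim2x)\cong S(V)\times S^1,\qquad B=(\partial N_0\times\R)/\tau .
\]
By Proposition~\ref{free}, some stabilization $\gamma^U$, formed with a map $h$, is isotopic to a system $\beta$ whose support consists of free orbits. Put $W=V\oplus U$ and $m=\dim W-\dim G$. Enlarging $U$, we may assume that
\begin{itemize}
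\item $U$ contains $U_0$;
\item the nonfree orbits form a subset of codimension at least $3$ in $U$;
\item $m\ge5$ and $m\equiv1\pmod4$.
\end{itemize}
For the second condition add enough copies of $\g$. For the third use the irreducible representation whose highest weight is the sum of the positive roots. It is self-dual and its dimension is a power of $3$, so it has a real form of odd dimension.

The free part of $S(V)\times U$ is simply connected. It is equivariantly diffeomorphic to the interior of a compact $G$-manifold, obtained from $S(V)\times D(U)$ by removing tubular neighbourhoods of the other strata in turn \cite{Dav}. Hence it contains a compact simply connected invariant submanifold $Y_0$ of codimension $0$ such that the support of $\beta$ lies in the interior of $Y=Y_0\times S^1$.

The manifold $Y'=\beta_\xi(Y)$ is invariant and does not depend on $\xi$. The action on $Y'$ is free, since $\beta_\xi$ is $K$-equivariant for $\xi\in X^K$. The orbit space $Y/G=(Y_0/G)\times S^1$ is an orientable $m$-manifold with fundamental group $\Z$.

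\smallskip
\emph{Surgery on the free part.} Choose a $G$-map $s\colon A\times U\to X$ and put
\[
f(z)=\beta_{s(z)}(z),\qquad b_z=(d\beta_{s(z)})_z,
\]
where $s$ is not differentiated. Then $b\colon TY\to TY'$ is an equivariant fibrewise isomorphism over the $G$-map $f\colon Y\to Y'$. Near $\partial Y$ the pair $(f,b)$ is a $G$-diffeomorphism with its differential.

Since $X$ is contractible, $f$ is nonequivariantly homotopic to a diffeomorphism. So the induced map $\bar f\colon Y/G\to Y'/G$ is a homotopy equivalence. We have
\[
TY/G\cong T(Y/G)\oplus(Y\times_G\g),
\]
and likewise for $Y'$. The map $f$ of principal bundles induces a fibrewise isomorphism of the second summands. Cancelling it from $b$ gives a stable map $\bar b$ of tangent bundles over $\bar f$. Thus $(\bar f,\bar b)$ is a degree one normal map.

We claim that it is normally bordant to the identity relative to the boundary. Let $E$ be an $m$-connected closed free $G$-manifold, for example a Stiefel manifold, and let $\sigma\colon E\to X$ be a $G$-map. The $G$-maps $(z,e)\mapsto s(z)$ and $(z,e)\mapsto\sigma(e)$ from $Y\times E$ to $X$ are $G$-homotopic. So $f\times\id_E$ is $G$-homotopic to the $G$-diffeomorphism
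\[
(z,e)\mapsto(\beta_{\sigma(e)}(z),e).
\]
This homotopy is covered by a homotopy from $b\times\id$ to the diagonal part of the differential of the diffeomorphism. The differential is block triangular, so we can continue linearly to the differential itself. Everything is stationary near $\partial Y\times E$.

Now divide by $G$. The bundle $(Y'\times E)/G\to Y'/G$ has a section, because $E$ is $m$-connected. Both ends of the homotopy are transverse to this section. Make the whole homotopy transverse to it, relative to the ends and the boundary. The preimage of the section is a normal bordism from $(\bar f,\bar b)$ to a diffeomorphism with its differential. This proves the claim.

The surgery obstruction of this bordism lies in
\[
L_{m+1}(\Z[\Z])\cong L_{m+1}(\Z)\oplus L_m(\Z)=L_{m+1}(\Z)=\Z/2;
\]
see \cite{Sh,Wa}. An element coming from $L_{m+1}(\Z)$ is doubled on passing to the connected double cover. Hence the double cover of the bordism can be surgered, relative to its boundary, to an $h$-cobordism with bundle data. This is a product, since $\mathrm{Wh}(\Z)=0$. Lift the resulting homotopy to the principal $G$-bundles. We conclude that on the double cover of $Y$ the pair $(f,b)$ is $G$-homotopic to $(\phi,d\phi)$ for a $G$-diffeomorphism $\phi$. The homotopy is stable on the bundle level and stationary near the boundary.

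\smallskip
\emph{Construction of $M$.} Pass to the infinite cyclic covers. The family
\[
\Gamma^U_\xi(x,u)=(\Gamma_{h(\xi,u)}(x),u)
\]
of diffeomorphisms $W\to N\times U$ determines a lift of $\gamma^U$, and the isotopy then determines a lift of $\beta$. Extend the corresponding lift of $\phi$ by this lift of $\beta$. We get a $G$-diffeomorphism
\[
\tilde\phi\colon(V\sm0)\times U\to\partial N_0\times\R\times U,\qquad\tilde\phi(4x,u)=\tau^2\tilde\phi(x,u).
\]

Choose $R$ so large that $h(\xi,u)$ is independent of $\xi$, and all the above homotopies are stationary, for $|u|\ge R-1$. In this region $\Gamma^U_\xi$ is equivariant and preserves $u$, and it equals $\tilde\phi$ when $|x|\ge1$.

By periodicity, for large $r$ the map $\tilde\phi$ sends $\{|x|>r,\ |u|\le R\}$ into $\partial N_0\times(0,\infty)\times U$. The image is the complement of a compact subset of $N\times\{|u|\le R\}$. Hence $\tilde\phi$ on $\{|x|>r\}$ and $\Gamma^U_\xi$ on $\{|u|>R\}$ combine to a $G$-diffeomorphism $\Phi$ from the complement of a compact set in $W$ onto the complement of a compact set in $N\times U$.

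Let $S\subset W$ be a large round sphere. Then $\Phi(S)$ bounds a compact invariant submanifold $\Delta\subset N\times U$ whose complement is an open collar. So $\Delta$ is contractible and has no fixed points. Glue $\Delta$ along $\Phi$ to the round disk bounded by $S$. The result is a homotopy sphere $M$ with one fixed point and tangent representation $W$ there.

\smallskip
\emph{The framing.} Since $N\times U$ is open in $W$, the bundle $TM$ is obtained from two product bundles by the equivariant clutching function $d\Phi\colon S\to\GL(W)$. It suffices to show that, stably and up to $G$-homotopy, this function extends over $\Delta$.

Use the homotopy from $(\phi,d\phi)$ to $(f,b)$, and then the isotopy from $\beta$ to $\gamma^U$. By periodicity, if $S$ is large enough, they move $S\cap\{|u|\le R\}$ within $\partial N_0\times(0,\infty)\times U$. They show that $d\Phi|_S$ is stably $G$-homotopic to
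\[
z\mapsto(d\Gamma^U_{s'(z)})_z ,
\]
where $s'\colon S\to X$ is any $G$-map that agrees with the lift of $s$ for $|u|\le R$. The family $\Gamma^U$ is defined on all of $W$, so this function is $G$-homotopic to $z\mapsto(d\Gamma^U_{s'(z)})_0$. The last function factors through $s'$, which extends over $\Delta$ by Corollary~\ref{univ}.
\end{proof}

The next construction is an equivariant version of the pairing between framed manifolds and homotopy spheres used by Bredon \cite{Bre67}.

\begin{prop}\label{sphere} Let $Q$ be a closed framed $G$-manifold which, with the action forgotten, is a framed boundary. Then $Q^G$ is $G$-realizable.
\end{prop}

\begin{proof} The framing gives an equivariant embedding $Q\times D(W')\subset S(W'')$ of codimension $0$, for some representations $W'$ and $W''$. We may write $W'=W_0\oplus\R^j$ with $W_0$ reduced and $j\ge1$. By Proposition~\ref{one}, choose $M$ whose tangent representation $W$ contains $V_0\oplus V_0^j\oplus W_0$ and satisfies $\dim W\ge\dim Q+6$.

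The normal bundle of $X\subset V_0$ in $W$ contains the product bundle with fibre $V_0^j\oplus W_0$. The bundle $X\times V_0$ has the nowhere zero invariant section $\xi\mapsto\xi$. So the normal bundle has the form $\nu\oplus(X\times W')$. Let $X_1$ be the disk bundle of $\nu$; it is contractible and has no fixed points. After rescaling, we get an invariant submanifold
\[
C=X_1\times D(W')\subset M
\]
of codimension $0$, lying in a linear chart at the fixed point and missing that point.

Both $C$ and $C'=X_1\times D(W'')$ are contractible with simply connected boundary. By the $h$-cobordism theorem they are diffeomorphic to disks, and so is $M\sm\Int C$. The sphere $\partial C'$ has no fixed points and contains $Q\times C\subset X_1\times S(W'')$. Put
\[
M'=\bigl(\partial C'\sm(Q\times\Int C)\bigr)\cup_{Q\times\partial C}\bigl(Q\times(M\sm\Int C)\bigr).
\]
This is a closed $G$-manifold with fixed point set $Q^G\times M^G\cong Q^G$. The identity of $\partial C$ extends to a homeomorphism between the disks $C$ and $M\sm\Int C$. Hence $M'$ is homeomorphic to the sphere $\partial C'$.

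It remains to identify the smooth structure, and for this we forget the action. Let $Q=\partial Q'$ as framed manifolds. Glue $Q'\times M$ to $C'$ along $Q\times C$. The resulting manifold has boundary $M'$. It is stably parallelizable, because $M$ is so and the framing of $C'$ induces the given framing of $Q$.

Up to homotopy this manifold is $Q'\times M$ with a cone attached to $Q\times\mathrm{pt}$. Its homology, with any coefficients, lies in degrees at most $\dim Q+1$ or at least $\dim W$. Its dimension is $\dim Q+\dim W+1$, so it has no middle-dimensional homology. Therefore its signature or Kervaire invariant vanishes, and $M'$ bounds a contractible manifold \cite{KM,Bro}. Thus $M'$ is a standard sphere.
\end{proof}

Now let $F$ be a closed stably parallelizable manifold whose components all have the same dimension. Give it the trivial action and any stable framing. Let $M$ be as in Proposition~\ref{one}. For every $k$, the product $Q=F\times M^k$ is a framed $G$-manifold with $Q^G\cong F$. By Nishida's theorem \cite{Nis}, every element of positive degree in the framed bordism ring is nilpotent. So for large $k$ the manifold $Q$ is a framed boundary after forgetting the action, and Proposition~\ref{sphere} shows that $F$ is $G$-realizable.

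This proves Theorem~\ref{suf}.

\end{document}
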